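\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,fullpage}
\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\T}{\mathsf T}
\newcommand{\D}{\mathsf D}
\newcommand{\LL}{\mathbb L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cX}{\mathcal X}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\carre}{\hfill$\Box$\medskip}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}

\title{Collapsing rarefaction rings for the three-dimensional\\
Kadomtsev-Petviashvili equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

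\begin{document}
\maketitle

\begin{abstract}
The KP-I equation is the transonic limit of the nonlinear Schr\"odinger equation with
nonzero conditions at infinity. In dimension three we construct finite energy solutions
of KP-I, with any prescribed Sobolev regularity, whose amplitude becomes infinite at a
finite time $T$, and we determine the singularity. The solution concentrates on a ring
of radius $\sqrt{2(T-t)}$, its cross-section converges after rescaling to the planar
lump, and its maximum is equivalent to $3/(2(T-t))$. All the mass, up to an arbitrarily
small amount, enters the collapse. As a consequence, the Gross-Pitaevskii flow amplifies
a fixed transonic profile by an arbitrarily large factor within a bounded KP time.
\end{abstract}

\noindent{\bf MSC (2020)} Main: 35B44, 35Q53. Secondary: 35B40, 35C08, 35Q55.

\tableofcontents

\section{Introduction}

This paper deals with the Kadomtsev-Petviashvili I equation in three space dimensions,
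\begin{equation}\tag{KP-I}
\p_tu+\p_x^3u+\p_x(u^2)-\p_x^{-1}\Delta_yu=0,\qquad (x,y)\in\R\times\R^2 .
\end{equation}
It governs long sound waves in media with positive dispersion. A basic example is the
nonlinear Schr\"odinger equation with nonzero conditions at infinity, and in particular
the Gross-Pitaevskii equation
\begin{equation}\tag{GP}
i\p_{\mathsf t}\Psi+\Delta_{\mathsf x}\Psi+(1-|\Psi|^2)\Psi=0,\qquad \mathsf x\in\R^3 ,
\end{equation}
for which $u$ is the rescaled depletion of the density. Chiron and Mari\c s \cite{CM}
proved that least action travelling waves converge, as their speed tends to the speed of
sound, to ground states of (KP-I). This established the upper branch of rarefaction
pulses found by Jones and Roberts \cite{JR}. Whenever their nonlinear coefficient is not
zero, the limit equation in \cite{CM} reduces to (KP-I) by a linear change of variables.

As recalled in \cite{CM}, rarefaction pulses in $\R^3$ are expected to be unstable and
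to turn into vortices (see \cite{B}). To do so they must first leave the transonic
regime. The mechanism proposed in Physics is the {\it collapse of sound}: the amplitude
of a solution of (KP-I) becomes infinite in finite time (\cite{KMS}; see also the review
\cite{K}). Nothing of the sort happens in the plane, where KP-I is globally well-posed
in the energy space \cite{IKT}.

The mathematical work on this question rests on the transverse virial identity. It was
used by Turitsyn and Falkovich \cite{TF} and by Saut \cite{S} for higher power
nonlinearities. Liu \cite{L} combined it with invariant sets, for a range of powers which
includes (KP-I). These arguments proceed by contradiction and concern the norm
$\|\nabla_yu\|_{L^2}$. They give neither a rate nor a profile, and Klein and Saut
\cite{KS} point out that such a description is missing. Our aim is to construct
collapsing solutions of (KP-I) and to follow them up to the singularity. We do not use
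the results of \cite{TF,S,L}.

\medskip

{\bf Notation and function spaces.} The scalar product and the norm of $L^2$ are
$\ip\cdot\cdot$ and $\|\cdot\|$. A function of $(x,y)$ is {\it radial} if it depends only
on $(x,|y|)$. Points of the plane are written $(x,z)$, and $(\xi,\eta)$ are the Fourier
variables. The symbol $\sim$ means that the ratio tends to $1$. We fix a smooth radial
cut-off $\chi$, equal to $1$ on the unit ball and to $0$ outside the ball of radius $2$.
For functions of $(t,x,y)$ we put
$$\|f\|_n(t)=\sum_{j\le n}\|\p_t^jf(t)\|_{H^n(\R^3)} .$$

{\bf Hamiltonian structure.} We write $u=\theta_x$ and solve
\begin{equation}\label{pot}
\cF(\theta):=\theta_t+\theta_{xxx}-\p_x^{-1}\Delta_y\theta+\theta_x^2=0 .
\end{equation}
The flow conserves the mass $\int u^2$ and the energy
$\int\frac12u_x^2+\frac12|\nabla_y\theta|^2-\frac13u^3$. Both are finite if
$\theta\in H^2$. The linear part of (KP-I) is a skew-adjoint Fourier multiplier. Hence
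the classical energy method gives local existence and uniqueness in $H^n(\R^3)$, $n\ge3$,
and a solution extends as long as it is bounded in $W^{1,\infty}$ (cf. \cite{IN}).

\medskip

{\bf Lumps.} For $c>0$ and $\beta\in\R$ let
$$(Q_{c,\beta},\Omega_{c,\beta})=6\,\nabla_{x,z}\,\p_x
\log\Big((x+\beta z)^2+cz^2+\frac3c\Big).$$
The lump $Q_{c,\beta}$ is a travelling wave of the planar KP-I equation, with velocity
$(c+\beta^2,-2\beta)$. We shall use the following result of Liu and Wei, written in our
normalization.

\begin{theo}[\cite{LW}, Theorems 1 and 2]\label{LW}
The operator $1-\p_x^2+\p_x^{-2}\p_z^2-2Q_{1,0}$ has exactly one negative eigenvalue,
counted with multiplicity. Every smooth solution of
$\p_x^2(e_{xx}-e+2Q_{1,0}e)=e_{zz}$ which tends to zero at infinity is a linear
combination of $\p_xQ_{1,0}$ and $\p_zQ_{1,0}$.
\end{theo}

\subsection{Collapse along a ring}

We begin with a formal computation. Bend a lump $Q_{c,\beta}$ into a thin ring
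$\{x=X(t),\ |y|=R(t)\}$. Its mass is proportional to $R\sqrt c$ and its energy to
$R\sqrt c\,(\beta^2-c/3)$. If both are conserved while $R\to0$, then $cR^2$ is constant
and $\beta^2\sim c/3$. After scaling, $c=3/(4R^2)$ and $\beta=1/(2R)$, so that
$$\frac{dR}{dt}=-\frac1R,\qquad \frac{dX}{dt}=\frac1{R^2}.$$
The radial thickness is of order $R^2$, so the ring becomes thinner relative to its
radius as it shrinks. This leads us to set
$$b=b(t)=\sqrt{2(T-t)},\qquad
Q(x,z)=Q_{\frac34,\frac12}(x,z)=6\,\p_x^2\log(x^2+xz+z^2+4).$$
Our main theorem shows that this motion is realized by exact solutions.

\begin{theo}\label{main}
Let $\ell\ge4$ be an integer and let $\kappa>0$. There exist $T>0$, a radial solution
$\theta\in C^\ell([0,T),H^\ell(\R^3))$ of \eqref{pot}, and $u^*\in L^2(\R^3)$ with
$\|u^*\|\le\kappa$, such that the solution $u=\theta_x$ of {\rm(KP-I)} has the form
\begin{equation}\label{ring}
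u(t,x,y)=\frac1{b^2}\,Q\Big(\frac{x-X(t)}b,\frac{|y|-R(t)}{b^2}\Big)+\tilde u(t,x,y),
\end{equation}
where, as $t\to T$,
\begin{equation}\label{laws}
\begin{gathered}
X(t)=\log\frac1b+O(b^{1/2}),\qquad R(t)=b+O(b^{3/2}),\\
\|\tilde u(t)-u^*\|+b\|\tilde u_x(t)\|+b^2\|\tilde u(t)\|_{L^\infty}\to0 .
\end{gathered}
\end{equation}
In particular $u$ blows up at time $T$, both in amplitude and in the energy space:
$$\|u(t)\|_{L^\infty}\sim\frac3{2(T-t)},\qquad
\|u_x(t)\|^2\sim\frac{\pi\|Q_x\|^2_{L^2(\R^2)}}{T-t}.$$
\end{theo}

The ring carries the mass $2\pi\|Q\|_{L^2(\R^2)}^2=24\sqrt3\,\pi^2$, and at most
$\kappa^2$ is left behind. This is a {\it strong} collapse, unlike the weak self-similar
regime discussed in \cite{K}. The singularity forms at $x=+\infty$, which the ring
reaches in finite time. By the scaling $\lambda^2u(\lambda^3t,\lambda x,\lambda^2y)$, one
may take either the mass or the initial amplitude as small as one wishes.

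For (GP) we use the transonic variables
\begin{equation}\label{trans}
t=\frac{\e^3\mathsf t}{2\sqrt2},\qquad x=\e(\sqrt2\,\mathsf t-\mathsf x_1),\qquad
y=\frac{\e^2\mathsf x_\perp}{\sqrt2}.
\end{equation}

\begin{cor}\label{GP}
Let $u$ be given by Theorem \ref{main} with $\ell\ge12$. There are global finite energy
solutions $\Psi_\e$ of {\rm(GP)} such that $u_\e=3\e^{-2}(1-|\Psi_\e|^2)$, written in the
variables \eqref{trans}, satisfies $u_\e(0)\to u(0)$ in $H^3$ and
$\sup_{[0,T']}\|u_\e-u\|=O(\e^2)$ for each $T'<T$. Consequently
$\|1-|\Psi_\e|^2\|_{L^\infty}=O(\e^2)$ at $t=0$, whereas
$$\liminf_{t\to T}\ \liminf_{\e\to0}\ \frac{T-t}{\e^2}\,
\big\|1-|\Psi_\e|^2\big\|_{L^\infty}(t)\ \ge\ \frac12 .$$
\end{cor}

Thus the uniform bounds behind the (KP-I) approximation of (GP), obtained locally in time
in \cite{CR}, cannot be global in dimension three. We do not prove that the collapse is
stable, that it occurs near the ground states, or that $\Psi_\e$ eventually vanishes.

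\subsection{Scheme of the proof of Theorem \ref{main}}

Collapsing rings were predicted for the focusing Schr\"odinger equation in \cite{FGW}.
They were constructed by Merle, Rapha\"el and Szeftel \cite{MRS} and by Holmer, Perelman
and Roudenko \cite{HPR}. We borrow the plan of \cite{MRS}: an approximate solution of high
order, a mixed energy and momentum estimate, and an integration backwards from the
singularity as in \cite{Me,Ma}.

\begin{prop}\label{approx}
Let $n,N\ge10$ and $\kappa>0$. There exist $t_0<T$ and a radial function
$\theta_a\in C^n([t_0,T),H^n)$ such that $u_a=\p_x\theta_a$ satisfies
\eqref{ring}--\eqref{laws} with $\|u^*\|\le\kappa$, and
$$\|\theta_a\|_n\le Cb^{-5n},\qquad\|\cF(\theta_a)\|_n\le Cb^N .$$
\end{prop}

This is the main step. In \cite{MRS} the profile decays exponentially, and one can expand
in powers of $b$ with localized coefficients. The lump decays only quadratically, and its
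tail radiates. We therefore split the solution into an inner and an outer part, in the
spirit of gluing methods (e.g. \cite{PKW}), but we cut in frequency. The inner part solves
an elliptic problem in the plane, in which the time derivative is a perturbation. The outer
part is an outgoing wave, computed forwards in time. It varies slowly in the frame of the
ring, because this frame moves along an exact symmetry of $\p_x\p_t-\Delta_y$. We replace
the inner time derivative by a finite difference of high order. The coupled system can then
be solved by one iteration scheme, with no loss of derivatives.

\begin{prop}\label{linear}
There is an absolute constant $N_*$ with the following property. Let $\theta_a$ be any of
the functions constructed in the proof of Proposition \ref{approx}, with $t_0$ close
enough to $T$. Let $t_1\ge t_0$, and let $v\in C^1([t_1,T),H^4)$ be radial, vanish near
$T$ and solve
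\begin{equation}\label{lin}
v_t+v_{xxx}-\p_x^{-1}\Delta_yv+2u_av_x=q .
\end{equation}
If $\|q\|_{H^2}\le b^{N'}$ on $[t_1,T)$ and $N'\ge N_*$, then $\|v\|\le Cb^{N'}$ on
$[t_1,T)$, with $C$ independent of $v$ and $t_1$.
\end{prop}

The equation is quasilinear, so we also need high norms. The usual Sobolev estimate would
cost a factor $\exp(C\int\|u_x\|_{L^\infty}dt)=\exp(C'/b)$, which no power of $b$ can
compensate. We differentiate in time instead. One time derivative is worth three
derivatives in $x$, so the commutators are of lower order and the losses are polynomial.

\begin{prop}\label{exact}
Let $\ell\ge4$. If $n$, and then $N$, are large enough in Proposition \ref{approx}, there
is a radial solution $\theta_a+v$ of \eqref{pot} on some interval $[t_0,T)$, with
$v\in C^\ell([t_0,T),H^\ell)$ and $\|v\|_\ell\le Cb$.
\end{prop}

Theorem \ref{main} follows from Propositions \ref{approx} and \ref{exact} after a
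translation in time, since $\max|Q|=Q(0)=3$.

\section{The linearization at the lump}

In the variables $(x+\beta z,\sqrt c\,z)$ the logarithm defining the lump is radial.
Direct integration gives the first of the identities
\begin{equation}\label{moments}
\|Q_{c,\beta}\|^2=24\pi\sqrt c,\qquad
\ip{Q_{c,\beta}}{\Omega_{c,\beta}}=\beta\,\|Q_{c,\beta}\|^2,\qquad
\|\Omega_{c,\beta}\|^2=\Big(\beta^2+\frac c3\Big)\|Q_{c,\beta}\|^2,
\end{equation}
and angular averages in Fourier space give the other two. Put
$\Omega=\Omega_{\frac34,\frac12}$ and $M=\|Q\|^2$. Then
\begin{equation}\label{balance}
\ip Q\Omega=\|\Omega\|^2=M/2 .
\end{equation}

Let $p=\xi^4+\xi^2-\xi\eta+\eta^2$, and let $K_0$, $K_0'$ be the multipliers with symbols
$\xi^2/p$, $\xi\eta/p$. We have $Q=K_0(Q^2)$ and $\Omega=K_0'(Q^2)$. Since
$\xi^2/p\le C(1+\xi^2+|\eta|)^{-1}$, the operator $K_0$ gains one derivative and $QK_0$ is
compact on $L^2$. Hence $L=K_0^{-1}-2Q$ is self-adjoint, with essential spectrum
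$[\frac34,\infty)$.

For small $\mu\in\R^2$ take $\beta=\frac12(1+\mu_2)$ and $c=1-\mu_1-\beta^2$. The lump
equation becomes
$K_0^{-1}Q_{c,\beta}=Q_{c,\beta}^2+\mu_1Q_{c,\beta}+\mu_2\Omega_{c,\beta}$. Therefore the
derivatives $Q_j$ of $Q_{c,\beta}$ with respect to $\mu_j$ at $\mu=0$ satisfy
$$LQ_1=Q,\qquad LQ_2=\Omega,\qquad \ip Q{Q_1}=-M/3 .$$
Fix $\zeta=(\zeta_1,\zeta_2)$ in $C_c^\infty(\R^2)$ such that
$(\ip{\zeta_i}{\p_jQ})_{i,j}$ is the identity matrix. On $L^2\times\R^2\times\R^2$ define
\begin{equation}\label{Linf}
\LL_\infty(f,\mu,\alpha)=\Big(f-2QK_0f-\mu_1Q-\mu_2\Omega-\alpha\cdot\zeta\,;\ 
\ip{K_0f}\zeta\,;\ \tfrac2M\ip{K_0f}{(Q,\Omega)}\Big).
\end{equation}

\begin{lem}\label{lump}
(i) If $e$ belongs to the form domain of $L$, is orthogonal to $Q,\zeta_1,\zeta_2$, and
$\ip{Le}e\le0$, then $e=0$.

(ii) $\LL_\infty$ is an isomorphism. If $\LL_\infty(f,\mu,\alpha)=(0;0;m)$, then
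\begin{equation}\label{response}
\mu_1=-m_1-m_2,\qquad\mu_2=2m_2-m_1,\qquad\tfrac4M\ip\Omega{K_0'f}=m_1+2m_2 .
\end{equation}
\end{lem}

\noindent{\it Proof.} An element of $\ker L$ solves $e=2K_0(Qe)$, so it lies in every
$H^n$. After a shear and a scaling, Theorem \ref{LW} shows that $\ker L$ is spanned by
$Q_x,Q_z$ and that $L$ has Morse index one.

(i) The space $Q^\perp$ is the $L$-orthogonal complement of the negative vector $Q_1$.
Thus $L\ge0$ on $Q^\perp$, and our assumption gives $Le\in\R Q$. Testing with $Q_1$ we get
$Le=0$, and then $e=0$ by the choice of $\zeta$.

(ii) Let $\LL_\infty(f,\mu,\alpha)=(0;0;m)$ and $e=K_0f$. Test the first component with
$\nabla Q$. Since $Q$ and $\Omega$ are even, we find $\alpha=0$. Hence
$e-\mu_1Q_1-\mu_2Q_2\in\ker L$. It follows that $Mm_1$, $Mm_2$ and $2\ip\Omega{K_0'f}$ are
the derivatives of the three quantities \eqref{moments} in the direction $\mu$. This gives
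\eqref{response}. If $m=0$, then $\mu=0$ and $e=0$, so $\LL_\infty$ is injective. It is a
compact perturbation of the identity, hence invertible. \carre

\section{Proof of Theorem \ref{main}}

\subsection{Self-similar variables and function spaces}

Let $s=\log(1/b)$, so that $ds/dt=b^{-2}$. A dot stands for $d/ds$. We write
$$\theta(t,x,y)=b^{-1}\Theta(s,x-s,Y),\qquad Y=y/b,\qquad r=|Y|,$$
and we keep the name $x$ for the translated variable. This change of unknown is an isometry
of $L^2(\R^3)$. It turns $b^2\p_t$ into $\T$ and $b^2\cF(\theta)$ into $F(\Theta)$, where
$$\T=\p_s-\p_x+Y\cdot\nabla_Y+1,\qquad
F(\Theta)=\T\Theta+b^2\Theta_{xxx}-\p_x^{-1}\Delta_Y\Theta+b\Theta_x^2 .$$
We work on $[s_0,\infty)$, with $s_0$ large, and $o(1)$ denotes a quantity which tends to
$0$ as $s_0\to\infty$, uniformly in $s\ge s_0$. The ring now lies near $\{x=0,\ r=1\}$ and
has thickness $b$. For a function $A$ on the plane we put $A_b=b^{-1}A(\cdot/b)$. The
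inner and outer parts will be separated at the scale
$$\de=b^{1/10}.$$
Fix an integer $k\ge10$. Until the end of Section \ref{sapprox}, constants may depend on
$k$ but not on $s_0$.

\step{Inner norms.} For $f=f(s,x,z)$ let
$$|f|_k(s)=\sum\|\Gamma_1\cdots\Gamma_jf(s)\|_{L^2(\R^2)},\qquad
\Gamma_i\in\{\p_s,\ b\p_x,\ b\p_z,\ z/\de\},$$
where the sum runs over all words of length $0\le j\le k$. For functions of $s$ alone only
$\p_s$ is used. The Sobolev and Leibniz inequalities give
\begin{equation}\label{alg}
b\|f\|_{L^\infty}\le C|f|_2,\qquad |bf_1f_2|_k\le C|f_1|_k|f_2|_k .
\end{equation}
A family of operators $A(s)$ on $L^2$ is {\it admissible} if $A$ and each of its iterated
commutators with the $\Gamma$'s are bounded uniformly in $s$. Then $|Af|_k\le C|f|_k$. If
$A^{-1}$ is uniformly bounded, it is admissible too, because
$[\Gamma,A^{-1}]=-A^{-1}[\Gamma,A]A^{-1}$ (as in \cite{Be}). We use the same notion on
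$L^2\times\R^4$, where only $\p_s$ acts on $\R^4$.

Let $P_0=b^2\p_x^4-\p_x^2+\p_x\p_z-\p_z^2$, with symbol
$p_b=b^2\xi^4+\xi^2-\xi\eta+\eta^2$. Set
$$\Pi=\chi(-i\de\nabla),\qquad G=P_0^{-1}(1-\Pi),\qquad K=-\p_x^2G,\qquad
K'=-\p_x\p_zG,\qquad\tilde z=z\chi(z/\sqrt\de).$$
We have $|\p_s^i\p_\eta^j(1/p_b)|\le C|(\xi,\eta)|^{-2-j}$, and $|(\xi,\eta)|\ge1/\de$ on
the support of the symbol of $G$. Therefore
\begin{equation}\label{adm}
(\de\nabla)^\gamma\Pi\ \ (\gamma\in\mathbb N^2),\quad\de^{-2}G,\quad\de^{-1}\nabla G,
\quad K,\quad K',\quad\tilde z/\sqrt\de\qquad\mbox{are admissible.}
\end{equation}
Choose numbers $c_j$ such that
$\p_s^\sharp f(s)=\de^{-1/2}\sum_{j<k}c_jf(s+j\sqrt\de)$, with $\de=\de(s)$, agrees with
$\p_sf$ on polynomials of degree less than $k$. Then
\begin{equation}\label{diff}
|\p_s^\sharp f|_k\le C\de^{-1/2}\sup_{[s,s+1]}|f|_k,\qquad
\|\p_s^\sharp f-\p_sf\|\le C\de^{(k-1)/2}\sup_{[s,s+1]}|f|_k .
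\end{equation}
Our first approximation is
$$h_0=\chi(z/\de)(Q^2)_b,\qquad g_0=-Gh_0,\qquad w_0=Kh_0,\qquad\omega_0=K'h_0 .$$

\begin{lem}\label{first}
We have $|h_0|_k\le C$ and
\begin{equation}\label{close}
\|w_0-Q_b\|+\|\omega_0-\Omega_b\|\le Cb/\de,\qquad
b\|w_0-Q_b\|_{L^\infty}+b\|\nabla(w_0-Q_b)\|=o(1).
\end{equation}
Moreover, each of the following quantities is $O(b^{4/5})$ in the norm $|\cdot|_k$:
$$bw_0^2-h_0,\quad\Pi h_0,\quad\nabla g_0,\quad z\omega_0,\quad\|w_0\|^2-M,\quad
\ip{w_0}{\omega_0}-\tfrac M2,\quad\|\omega_0\|^2-\tfrac M2 .$$
\end{lem}

\noindent{\it Proof.} Since $|\nabla^jQ|\le C_j(1+|x|+|z|)^{-2-j}$, all the norms
$|h_0|_j$ are bounded. The same decay gives $\|h_0-(Q^2)_b\|\le C(b/\de)^3$,
$\|zh_0\|\le Cb$ and $\|\hat h_0\|_{L^\infty}\le Cb$. The last bound implies
$\|\Pi h_0\|\le Cb/\de$. This proves the first part of \eqref{close}, and the second part
follows by interpolation. As $bQ_b^2=(Q^2)_b$, we also get $\|bw_0^2-h_0\|\le Cb/\de$. The
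symbols of $\nabla G$ and $[z,K']$ are $O(|(\xi,\eta)|^{-1})$. Splitting the frequencies
at $1/b$ we find
$$\|\nabla g_0\|+\|z\omega_0\|\le Cb|\log b|^{1/2}.$$
In view of \eqref{balance}, all the listed quantities are $O(b^{9/10})$ in $|\cdot|_0$.
They are bounded in every $|\cdot|_j$. We conclude by interpolating with respect to one
$\Gamma$ at a time, using for $\p_s$ the Landau-Kolmogorov inequality on $[s,\infty)$.
\carre

\step{Outer norms.} For radial $\phi=\phi(s,x,Y)$ let
$$[\phi]_k(s)=\sum_{i+j\le k,\ i+j+|\gamma|\le k+3}
\de^{\,i+|\gamma|}\,\|\nabla_{x,Y}^\gamma\T^i\p_s^j\phi(s)\|_{L^2(\R^3)} .$$
We have $\|\phi\|_{L^\infty}\le C\de^{-3/2}\sum_{|\gamma|\le2}\|(\de\nabla)^\gamma\phi\|$,
hence $[\phi_1\phi_2]_k\le C\de^{-3/2}[\phi_1]_k[\phi_2]_k$. Suppose that $\cS$ vanishes
near $s_0$, and let $\psi$ solve
\begin{equation}\label{wave}
\T\psi-\p_x^{-1}\Delta_Y\psi=-\cS,\qquad\psi(s_0)=0 .
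\end{equation}
The propagator is unitary and commutes with translations in $s$. In the original variables
it commutes with translations in $(t,x,y)$. The operators $\T^i$ and $b^{2i}\p_t^i$ are
triangular linear combinations of each other, $\nabla_Y=b\nabla_y$, and $b$ decreases.
Duhamel's formula therefore gives
\begin{equation}\label{duh}
\|\nabla^\gamma\T^i\p_s^j\psi(s)\|\le
C\sum_{i'\le i}\int_{s_0}^s\|\nabla^\gamma\T^{i'}\p_s^j\cS\| .
\end{equation}
Since $\de$ decreases too, $[\psi]_k\le C\int_{s_0}^s[\cS]_k$ and
$[\psi_x]_k\le C\int_{s_0}^s[\cS_x]_k$.

\subsection{Proof of Proposition \ref{approx}}\label{sapprox}

\step{Step 1. The truncated system.} The unknown is $U=(f,\mu,\alpha,m,a,\phi)$. Here $f$
is an inner function, $\phi$ is a radial outer function, and $\mu,\alpha,m,a$ are functions
of $s$ with values in $\R^2$. We use the norm
$$\|U\|_{\mathbb X_k}=\sup_{s\ge s_0}\Big(b^{-1/2}\,|(f,\mu,\alpha,m,a)|_k+[\phi]_k\Big),$$
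all the derivatives involved being continuous in $s$. The centre of the ring is at $x=a_1$,
$r=1+a_2$. With $\chi_0(r)=\chi(8(r-1))$, we pass from the plane to space and back by
$$(EA)(x,Y)=\chi_0(r)A(x-a_1,r-1-a_2),\qquad
\varphi(x,z)=(\chi_0\phi)\big|_{(x+a_1,\ r=1+a_2+z)} .$$
Put
$$h=h_0+f,\qquad g=-Gh,\qquad w=g_{xx}=Kh,\qquad\omega=g_{xz}=K'h,\qquad
\tilde r=1+a_2+\tilde z .$$
The {\it inner equations} are
\begin{gather}
h=bw^2+2bw\varphi+\mu_1w+\mu_2\omega+(\p_s^\sharp+1)g_x+\tilde z\omega
-\frac{g_z}{\tilde r}+\alpha\cdot\zeta_b,\label{I1}\\
\ip{Kf}{\zeta_b}=0,\qquad\|w\|^2=M(1+m_1),\qquad\ip w\omega=M(\tfrac12+m_2).\label{I2}
\end{gather}
The {\it modulation equations} are
\begin{gather}
\dot a_1=-\mu_1,\qquad\dot a_2=a_2-\mu_2,\label{M1}\\
(\p_s+1)\|w\|^2=2\int_{\R^2}\Big(\frac{w\omega}{\tilde r}-bw^2\varphi_x\Big),\qquad
(\p_s+2)\ip w\omega=2\int_{\R^2}\Big(\frac{\omega^2}{\tilde r}-bw^2\varphi_z\Big).
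\label{M2}
\end{gather}
The {\it outer equation} is $\phi=\psi_x$, where $\psi$ solves \eqref{wave} with
\begin{equation}\label{O}
\cS=(1-\chi(s-s_0))\Big(E\Pi h+\Pi_x(b^2\phi_{xx}+b\phi^2)\Big),\qquad
\Pi_x=\chi(-i\de^2\p_x).
\end{equation}

\step{Step 2. Estimates for $\|U\|_{\mathbb X_k}\le1$.} When $\p_s$ falls on the
translation by $a$, it produces a space derivative with a coefficient of size
$b^{1/2}\le\de$. Hence the derivatives of $\varphi$ and $\nabla\varphi$ of order at most
$k$ with respect to $\p_s,b\p_x,b\p_z$ are $O(\de^{-5/2})$ in $L^\infty$. This is where the
three additional space derivatives in $[\cdot]_k$ are used. We obtain
\begin{equation}\label{coupling}
|bw\varphi|_k+\Big|\,b\int w^2\nabla\varphi\,\Big|_k\le Cb\de^{-5/2}=Cb^{3/4}.
\end{equation}
For the same reason, and because $\Pi h$ has frequencies $O(1/\de)$, we have
$[E\Pi h]_k\le C|\Pi h|_k\le Cb^{1/2}$. The other terms of \eqref{O} are
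$O(b^2\de^{-4}+b\de^{-3/2})$. All the $x$-frequencies of $\cS$ are $O(\de^{-2})$, so
\begin{equation}\label{source}
[\cS]_k\le Cb^{1/2},\qquad[\cS_x]_k\le Cb^{3/10},\qquad[\psi]_k+[\psi_x]_k=o(1).
\end{equation}

Let $\LL(s)$ be given by \eqref{Linf} with $K$ in place of $K_0$, with the potential $bw_0$
in place of $Q$ in the term $2QK_0f$, and with $w_0,\omega_0,\zeta_b$ in place of the
vectors $Q,\Omega,\zeta$. This family is admissible. After conjugation by the unitary
dilation $A\mapsto A_b$, it converges in norm to $\LL_\infty$. Indeed, we have
\eqref{close}, the rescaled $K$ tends strongly to $K_0$, and the difference multiplied by
$Q$ has Hilbert-Schmidt norm $O(b/\de)$. By Lemma \ref{lump}, $\LL^{-1}$ exists and is
admissible. Equations \eqref{I1}--\eqref{I2} read
\begin{equation}\label{ell}
(f,\mu,\alpha)=\LL^{-1}\big((0;0;m)+\cN_1(U)\big),
\end{equation}
where the three components of $\cN_1$ are
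$$bw_0^2-h_0+b(Kf)^2+2bw\varphi+\mu_1Kf+\mu_2K'f+(\p_s^\sharp+1)g_x+\tilde z\omega
-\frac{g_z}{\tilde r},$$
then $0$, and $-M^{-1}\ip{Kf}{(Kf,K'f)}$. By Lemma \ref{first} and \eqref{diff}, the terms
due to $h_0$ are $O(\de^{-1/2}b^{4/5})=O(b^{3/4})$. The quadratic terms are $O(b)$ by
\eqref{alg}. The contribution of $f$ to the last three terms is $O(\sqrt\de\,b^{1/2})$ by
\eqref{adm} and \eqref{diff}. With \eqref{coupling}, this gives
$|\cN_1|_k\le C\sqrt\de\,b^{1/2}$.

In \eqref{M2} we insert \eqref{I2} and the identity
$$\frac1{\tilde r}=\frac1{1+a_2}-\frac{\tilde z}{(1+a_2)\tilde r}.$$
The constant terms cancel, thanks to \eqref{balance}. By Lemma \ref{first},
\eqref{coupling} and the bound $|\tilde z\omega|_k\le C\sqrt\de\,b^{1/2}$, we are left with
$$\dot m_1=-m_1+2m_2-a_2+\dots,\qquad
\dot m_2=-2m_2+\tfrac4M\ip{\omega_0}{K'f}-a_2+\dots,$$
where the dots are $O(\sqrt\de\,b^{1/2})$ in $|\cdot|_k$. Next we substitute \eqref{ell}
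for $f$ in the linear term and for $\mu$ in \eqref{M1}. The resulting coefficients of $m$
have bounded derivatives of all orders, and their limits are given by \eqref{response}.
Hence their derivatives tend to zero. The modulation equations become
\begin{equation}\label{ode}
(\p_s-B)\begin{pmatrix}m\\a\end{pmatrix}=\cN_2(U),\qquad
B=\begin{pmatrix}-1&2&0&-1\\1&0&0&-1\\1&1&0&0\\1&-2&0&1\end{pmatrix},\qquad
|\cN_2|_k=o(1)\,b^{1/2}.
\end{equation}
The eigenvalues of $B$ are $0,0,2,-2$. We integrate from $s_0$ on the stable line and from
$+\infty$ on the complementary invariant space. This defines a right inverse of $\p_s-B$
which is bounded, uniformly in $s_0$, for the norm $\sup e^{s/2}|\cdot|_k$.

\step{Step 3. Solution of the system.} Given $U$ in the unit ball of $\mathbb X_k$, we
compute a new $(m,a)$ from \eqref{ode}. Then \eqref{ell}, with this new $m$, gives a new
$(f,\mu,\alpha)$, and \eqref{O} gives a new $\phi=\psi_x$. By Step 2 the image has norm
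$o(1)$.

Let $U,U'$ be in the ball and put $d=\|U-U'\|_{\mathbb X_{k-1}}$. Apart from the
translations by $a$, all the terms above are multilinear, with coefficients which are smooth
in $a_2$. Their differences thus obey the same bounds at order $k-1$, multiplied by $Cd$. A
difference of two translations costs one space derivative and a factor
$|a-a'|_{k-1}/\de\le d$. This derivative is available, since $U$ and $U'$ are bounded at
order $k$. Hence the map is Lipschitz for the $\mathbb X_{k-1}$ norm, with constant $o(1)$.
For $s_0$ large the iterates converge to a solution of \eqref{I1}--\eqref{O} with
$\|U\|_{\mathbb X_{k-1}}\le1$. The estimates of Step 2 hold for it at order $k-1$.

\step{Step 4. The error.} We set
$$\Theta=Eg_x+\psi,\qquad W=\Theta_x=Ew+\phi,$$
and take $s\ge s_0+2$. Call a function {\it negligible} if its $L^2$ norm is
$O(\de^{(k-2)/2})$. The following are negligible:
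\begin{itemize}
\item the restrictions of $g,\nabla g,w,z\omega$ to $\{|z|\ge\sqrt\de\}$, because of the
weights $z/\de$;
\item $(\p_s-\p_s^\sharp)g_x$, by Taylor's formula at order $k-1$, as in \eqref{diff};
\item $(1-\Pi_x)(b^2\phi_{xx}+b\phi^2)$, since
$\|(1-\Pi_x)A\|\le C\de^j\|(\de\p_x)^jA\|$.
\end{itemize}
By \eqref{M1}, the operator $\p_x\T+b^2\p_x^4-\Delta_Y$ acts on functions of
$(s,x-a_1,z)$, where $z=r-1-a_2$, as
$$P_0+\mu_1\p_x^2+\mu_2\p_x\p_z+(\p_s+1)\p_x+z\p_x\p_z-r^{-1}\p_z .$$
The cut-off $\chi_0$ differs from $1$ only where $|z|\ge\sqrt\de$. So \eqref{wave} and
\eqref{O} show that $F(\Theta)-E\cR$ is negligible, where
$$\cR=P_0g-\Pi h+bw^2+2bw\varphi+\mu_1w+\mu_2\omega+(\p_s+1)g_x+z\omega
-\frac{g_z}{\tilde r}.$$
Since $P_0g-\Pi h=-h$, equation \eqref{I1} shows that $\cR+\alpha\cdot\zeta_b$ is
negligible.

It remains to bound $\alpha$. The functions $h,w,\omega$ are orthogonal to $\nabla w$,
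because the corresponding symbols are odd. So is $w^2$. Using $w_z=\omega_x$ and
integrating by parts we find
\begin{align*}
\ip\cR{w_x}&=-\tfrac12(\p_s+2)\|w\|^2+\tfrac12\|w\|^2
+\int\Big(\frac{w\omega}{\tilde r}-bw^2\varphi_x\Big),\\
\ip\cR{w_z}&=-\tfrac12(\p_s+2)\ip w\omega
+\int\Big(\frac{\omega^2}{\tilde r}-bw^2\varphi_z\Big).
\end{align*}
Both vanish by \eqref{M2}. The matrix $\ip{\zeta_b}{b\nabla w}$ is close to the identity,
so $\alpha\cdot\zeta_b$ is negligible. We have proved that
\begin{equation}\label{flat}
\|F(\Theta)\|\le Cb^{(k-2)/20}.
\end{equation}

\step{Step 5. Conclusion.} Let $\theta_a$ correspond to $\Theta$, and take $k\ge4n+10$. In
our norms, $\p_t$ costs at most $b^{-3}$ and $\nabla_{x,y}$ at most $b^{-2}$. Thus
$\|\theta_a\|_n\le Cb^{-5n}$, and the explicit terms in Step 4 give
$\|\cF(\theta_a)\|_{2n}\le Cb^{-10n-5}$. We interpolate this with \eqref{flat}, first in
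time on $[t,\frac{t+T}2]$ and then in space. We get
$\|\cF(\theta_a)\|_n\le Cb^{k/80-C_n}$, where $C_n$ depends only on $n$. This is $O(b^N)$
for $k$ large.

Put $X=s+a_1$ and $R=b(1+a_2)$. By \eqref{source}, $\cS_x$ is integrable in $s$ with values
in $L^2$. So $\phi$, written in the original variables, converges in $L^2$ as $t\to T$.
Its limit $u^*$ has norm $o(1)$, which is at most $\kappa$ for $s_0$ large. Finally
\eqref{laws} follows from \eqref{close}, from $|f|_2\le b^{1/2}$, from the decay of $Q$,
and from $b\|\phi\|_{L^\infty}+b\|\phi_x\|\le Cb\de^{-3/2}$. \carre

\subsection{Proof of Proposition \ref{linear}}

In this section all constants are absolute, provided that $s_0$ is large, depending on $k$.
Indeed, we only use the following facts. First, $|f|_3+|a|_2\le b^{1/2}$ and
$[\phi]_1\le1$. Second, by \eqref{duh} and \eqref{source}, the derivatives of $\psi$ of
order at most two with respect to $\T$ and $\nabla$ are $o(1)$ in $L^2$. Third,
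$\|\cF(\theta_a)\|_3\le1$.

\step{Step 1. The moving frame.} We keep the letters $v$ and $q$ for the self-similar
versions of $v$ and $b^2q$. Thus $\|q\|_{H^2}\le Cb^{N'+2}$. Let
$$Z=\chi(4(r-1))\,(r-\dot a_2)\frac Yr,\qquad A=Z\cdot\nabla_Y+\tfrac12{\rm div}Z,\qquad
\D=\T+(1+\dot a_1)\p_x-A,$$
where we take $0\le\chi\le1$. The operator $\D-\p_s$ is skew-symmetric. On the support of
$\chi_0$ we have $\D=\p_s+\dot a_1\p_x+\dot a_2(\p_r+\frac1{2r})$, so $\D$ follows the
ring. Equation \eqref{lin} becomes
$$\D v=\cL v+q,\qquad
\cL v=(1+\dot a_1)v_x-b^2v_{xxx}+\p_x^{-1}\Delta_Yv-Av-2bWv_x .$$
The form $\cB(v,v')=\ip{\cL v}{v'_x}$ is symmetric, $\cB(v,\cL v)=0$, and
$$\cB(v,v)=\cB_0(v)-2\int bWv_x^2,\qquad
\cB_0(v)=\int(1+\dot a_1)v_x^2+b^2v_{xx}^2+|\nabla_Yv|^2-v_x\,Z\cdot\nabla_Yv .$$
Since $|Z|\le\frac85$, the integrand of $\cB_0$ is uniformly positive definite. Hence
$\cB_0(v)+\|v\|^2$ is equivalent to $\|v\|_*^2=\|v\|_{H^1}^2+b^2\|v_{xx}\|^2$.

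The commutators $[\D,\nabla_Y]$ and $[\D,A]$ are first order operators with bounded
coefficients. The functions $bW$ and $[\D,bW]$ are bounded. For $Ew$ this holds because
$\D$ acts on $w$ as $\p_s$, up to bounded terms of order zero. The part due to $\phi$ is
$O(b\de^{-5/2})$. Therefore
\begin{equation}\label{dB}
\frac d{ds}\cB(v,v)=2\cB(v,\D v)+O(\|v\|_*^2).
\end{equation}

\step{Step 2. Coercivity.} Let $\Phi=E\zeta_b$. We claim that there is $c_0>0$ such that
\begin{equation}\label{coer}
\cB(v,v)+c_0^{-1}\ip W{v_x}^2\ge c_0\,\cB_0(v)\qquad
\mbox{for all radial $v\in H^2$ with }\ip{v_x}\Phi=0,
\end{equation}
for any $b,a,\dot a,W$ satisfying
$$b+|a|+|\dot a|+\|W-EQ_b\|+b\|W-EQ_b\|_{L^\infty}\le c_0 .$$
In our situation the left-hand side of this condition is $o(1)$.

If the claim fails, there are counterexamples $v_j$ with $c_0=1/j$ and $\cB_0(v_j)=1$. Then
$\ip W{\p_xv_j}\to0$ and $\liminf2\int bW(\p_xv_j)^2\ge1$. Regard $v_j$ as a function of
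the planar variables $\big(\frac{x-a_1}b,\frac{r-1-a_2}b\big)$. After subtracting
constants, it is bounded in $H^1_{loc}$, and $\p_x^2v_j$ is bounded in $L^2_{loc}$. By
Rellich's theorem and interpolation, a subsequence of $\p_xv_j$ converges in $L^2_{loc}$
to some $e$. By lower semicontinuity, $e$ is in the form domain of $L$ and
$2\pi\ip{K_0^{-1}e}e\le1$. Since $Q$ lies in $L^2$ and tends to zero at infinity, we get
$4\pi\int Qe^2\ge1$, and $e$ is orthogonal to $Q,\zeta_1,\zeta_2$. This contradicts Lemma
\ref{lump} (i).

\step{Step 3. The translation modes.} Let $V_1=W$ and $V_2=\T\Theta$. The functions $V_1$
and $b^{-2}V_2$ correspond to $\p_x\theta_a$ and $\p_t\theta_a$. Differentiating
$\cF(\theta_a)$ we thus get
$$\D V_1=\cL V_1+q_1,\qquad\D(b^{-2}V_2)=\cL(b^{-2}V_2)+q_2,\qquad\|q_j\|_{H^2}\le C .$$
Explicitly,
$$V_2=E\big((\p_s+1)g_x-(1+\dot a_1)w+(r-\dot a_2)\omega\big)+r\chi_0'g_x+\T\psi .$$
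It follows that $V_1=EQ_b+o(1)$ and $V_2=E(\Omega_b-Q_b)+o(1)$ in $L^2$, and that
\begin{equation}\label{modes}
\|V_j\|+\|\D V_j\|+\|\cL V_j\|\le C .
\end{equation}
Since $\Omega_x=Q_z$, the matrix $b\ip{\p_xV_j}{\Phi_i}$ is close to
$2\pi\big(\begin{smallmatrix}1&-1\\0&1\end{smallmatrix}\big)$. So we may write
$$v=v^\perp+\lambda_1V_1+\lambda_2b^{-2}V_2,\qquad\ip{v^\perp_x}\Phi=0 .$$
With $\nu=(\dot\lambda_1,b^{-2}\dot\lambda_2)$ and
$\tilde q=q-\lambda_1q_1-\lambda_2q_2$, we have
\begin{equation}\label{perp}
\D v^\perp=\cL v^\perp+\tilde q-\nu_1V_1-\nu_2V_2 .
\end{equation}
Differentiating the orthogonality conditions gives
$$\sum_j\nu_j\,b\ip{\p_xV_j}{\Phi_i}
=-b\,\cB(v^\perp,\Phi_i)+b\ip{\tilde q_x}{\Phi_i}+b\ip{v_x^\perp}{\D\Phi_i}.$$
As $b\|\Phi_i\|_*+\|\Phi_i\|+\|\D\Phi_i\|\le C$, we obtain
$|\nu|\le C(\|v^\perp\|_*+\|\tilde q\|_{H^2})$.

\step{Step 4. Conclusion.} Consider
$$\cG=\cB(v^\perp,v^\perp)+c_0^{-1}\ip W{v_x^\perp}^2+\|v^\perp\|^2+|\lambda|^2 .$$
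By \eqref{coer}, it is equivalent to $\|v^\perp\|_*^2+|\lambda|^2$. We have
$\ip{W_x}{V_1}=0$ and $\ip{W_x}{V_2}=-\ip W{\T W}=-\ip W{q_1}$. Hence \eqref{dB} and
\eqref{perp} yield
\begin{align*}
\tfrac d{ds}\cB(v^\perp,v^\perp)&=2\cB(v^\perp,\tilde q)
-2\textstyle\sum_j\nu_j\ip{\cL V_j}{v_x^\perp}+O(\|v^\perp\|_*^2),\\
\tfrac d{ds}\ip W{v_x^\perp}&=\ip{q_1}{v_x^\perp}+\ip W{\tilde q_x}-\nu_2\ip W{q_1},\\
\tfrac d{ds}\|v^\perp\|^2&=2\ip{v^\perp}{\tilde q-2bWv_x^\perp-\nu_1V_1-\nu_2V_2}.
\end{align*}
By \eqref{modes} and the bound on $\nu$, we get $|\dot\cG|\le C_*(\cG+\|q\|_{H^2}^2)$ with
an absolute constant $C_*$. Since $\cG$ vanishes for large $s$,
$$\cG(s)\le C\int_s^\infty e^{C_*(s'-s)}e^{-(2N'+4)s'}\,ds'\le Cb^{2N'+4}
\qquad\mbox{if }N'\ge N_*:=C_* .$$
It remains to note that $\|v\|\le Cb^{-2}\cG^{1/2}$. \carre

\subsection{Proof of Proposition \ref{exact}}

We return to the variables $(t,x,y)$. Let $\rho=(1+\xi^4+|\eta|^2)^{1/4}$ and
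$\|v\|_{(l)}=\|\rho^l\hat v\|$. Since $\rho^{-3}\in L^2(\R^3)$, for $l\ge3$ this is an
algebra norm, and it controls the $L^\infty$ norm. The symbol of the linear part satisfies
\begin{equation}\label{symbol}
\Big|\xi^3+\frac{|\eta|^2}\xi\Big|=\frac{\rho^4-1}{|\xi|}\ge\rho^3-1 .
\end{equation}

Put $J=2\ell+6$ and $n=4J+12$. Let $N_1\ge N_*$, to be chosen in terms of $J$, and take
$N=2N_1+2n$ in Proposition \ref{approx}. For an integer $i\ge1$, the function
$\cF_i=\chi(s/i)\cF(\theta_a)$ vanishes near $T$, and $\|\cF_i\|_n\le Cb^{2N_1}$ uniformly
in $i$. We solve backwards
\begin{equation}\label{back}
v_t+v_{xxx}-\p_x^{-1}\Delta_yv=\cN:=-2u_av_x-v_x^2-\cF_i,\qquad v=0\mbox{ near }T .
\end{equation}
The energy method gives a unique maximal solution $v_x\in C(H^{n-2})$ of the differentiated
equation. It is radial, and it extends as long as it is bounded in $W^{1,\infty}$.
Duhamel's formula then defines $v\in C(H^{n-2})$. Write $v_j=\p_t^jv$ and
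$\cN_j=\p_t^j\cN$. We use alternately the identity $v_{xt}=\Delta_yv-\p_x^4v+\p_x\cN$ and
Duhamel's formula, which commutes with $\p_t$. This gives $v_j\in C(H^{n-2-4j})$ for
$j\le J+1$, which justifies the computations below.

Assume that on an interval $[t_1,T)$ we have
\begin{equation}\label{boot}
\|v\|\le b^{N_1},\qquad\cX:=\sum_{j\le J}\|v_j\|_{(2+3(J-j))}\le1 .
\end{equation}
We shall improve both bounds, with constants independent of $i$ and $t_1$.

\step{Step 1. The low norm.} By interpolation, $\|v\|_{(5)}\le Cb^{3N_1/4}$. Hence
$\|v_x^2+\cF_i\|_{H^2}\le Cb^{3N_1/2}$, and Proposition \ref{linear} gives
$\|v\|\le Cb^{3N_1/2}$.

\step{Step 2. The intermediate norms.} Let $\sigma=1/(J(3J+2))$. Call a quantity
{\it small} if it is $O(b^{\sigma N_1-C_J})$, for some $C_J$ depending only on $J$. We
extend $v$ by zero beyond $T$. The Landau-Kolmogorov inequality on $[t,\infty)$ gives
$\|v_j\|\le Cb^{N_1/J}$ for $j<J$. Interpolating with $\cX\le1$, and then using the algebra
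property and $\|\theta_a\|_n\le Cb^{-5n}$, we see that
\begin{equation}\label{inter}
\|v_j\|_{(1+3(J-j))}\quad\mbox{and}\quad\|\cN_j\|_{(3(J-j))}\quad
\mbox{are small for }j<J .
\end{equation}
Since $\p_xv_J=(\Delta_y-\p_x^4)v_{J-1}+\p_x\cN_{J-1}$, the norm $\|\p_xv_J\|$ is small as
well.

\step{Step 3. The top norm.} Let $u=u_a+v_x$ and write $\cN_J=-2u\,\p_xv_J+H$. The term $H$
involves only the $\p_xv_j$ with $j<J$, so $\|H\|_{(3)}$ is small by \eqref{inter}. Also
$\|u\|_{L^\infty}+\|u_t\|_{L^\infty}\le Cb^{-5n}$. Hence $\|v_J\|\le\int_t^T\|\cN_J\|$ is
small. For the linearized energy
$$\mathcal E(v,v')=\int v_{xx}v'_{xx}+\nabla_yv\cdot\nabla_yv'-2uv_xv'_x ,$$
the Hamiltonian structure gives
$$\frac d{dt}\mathcal E(v_J,v_J)=-2\int u_t(\p_xv_J)^2+2\mathcal E(v_J,H).$$
The right-hand side is small, because $\|v_J\|_{(2)}\le1$. Integrating from $T$, we find
that $\|v_J\|_{(2)}^2$ is small. Finally, for $j<J$ and $l=3(J-j)-1$, \eqref{back} and
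\eqref{symbol} imply
$$\|v_j\|_{(l+3)}\le\|v_{j+1}\|_{(l)}+\|\cN_j\|_{(l)}+\|v_j\|_{(l)} .$$
A descending induction on $j$ yields $\cX\le Cb^{\sigma N_1/2-C_J}$. We fix $N_1$ so large
that $\cX\le Cb$.

\step{Step 4. Conclusion.} If $t_0$ is close to $T$, both bounds in \eqref{boot} are
strictly improved for $t_1\ge t_0$. By continuity, for every $i$ the solution of
\eqref{back} exists on $[t_0,T)$ and satisfies $\cX\le Cb$. In particular
$\|v\|_{\ell+1}\le Cb$. As $i\to\infty$, a subsequence converges weakly, and strongly on
compact sets. The limit belongs to $C^\ell([t_0,T),H^\ell)$, satisfies $\|v\|_\ell\le Cb$,
and solves \eqref{back} with $\cF(\theta_a)$ in place of $\cF_i$. This means that
$\cF(\theta_a+v)=0$. \carre

\section{The Gross-Pitaevskii equation}

\noindent{\it Proof of Corollary \ref{GP}.} Approximation results of this type are known
(\cite{CR,C}). We include a short proof on the whole interval $[0,T']$, by a modulated
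energy argument (cf. \cite{LZ}). Below, $\nabla$ and $\Delta$ refer to the variable
$\mathsf x$. Define
$$S=\frac{\e}{3\sqrt2}\,\theta(t,x,y),\qquad
\varrho=1-S_{\mathsf t}-|\nabla S|^2-\tfrac12\Delta S_{\mathsf t},\qquad
\Psi_a=\sqrt\varrho\,e^{iS}.$$
With remainders measured in $H^3(dx\,dy)$, uniformly for $t\le T'$, we have
$\varrho=1-\frac13\e^2u+O(\e^4)$ and
\begin{align*}
S_{\mathsf t}+|\nabla S|^2+\varrho-1-\frac{\Delta\sqrt\varrho}{\sqrt\varrho}&=O(\e^6),\\
\varrho_{\mathsf t}+2\,{\rm div}(\varrho\nabla S)
&=-\frac{\e^5}{3\sqrt2}\,\p_x\cF(\theta)+O(\e^7)=O(\e^7).
\end{align*}
Hence $i\p_{\mathsf t}\Psi_a+\Delta\Psi_a+(1-\varrho)\Psi_a=\cR\Psi_a$, where $\nabla\cR$
and ${\rm Im}\,\cR$ are $O(\e^7)$ in $L^\infty$ and $O(\e^{9/2})$ in $L^2(d\mathsf x)$.

Equation (GP) is globally well-posed in $1+H^1(\R^3)$ \cite{BS}, and higher regularity
persists. Let $\Psi_\e$ be the solution with initial value $\Psi_a(0)$, and put
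$v=\Psi_\e/\Psi_a$. Then
$$i(v_{\mathsf t}+2\nabla S\cdot\nabla v)+\varrho^{-1}{\rm div}(\varrho\nabla v)
+\varrho(1-|v|^2)v=-\cR v .$$
Let $I=\int\varrho|\nabla v|^2+\frac12\varrho^2(1-|v|^2)^2\,d\mathsf x$. The last two terms
on the left of the equation form the Hamiltonian flow of $I$, so they do not contribute to
its derivative. The transport term and the variation of $\varrho$ contribute $O(\e^3I)$,
because $\nabla^2S$, $\nabla\varrho$ and $\varrho_{\mathsf t}$ are $O(\e^3)$. The
right-hand side contributes
$$\int2\varrho\,{\rm Re}\big(iv\,\nabla\cR\cdot\nabla\bar v\big)
+2\big(\varrho^2(1-|v|^2)|v|^2-\varrho|\nabla v|^2\big){\rm Im}\,\cR\ d\mathsf x .$$
Both $|v|$ and $|v|^2$ are at most $1+|1-|v|^2|$. Therefore
$dI/d\mathsf t\le C\e^3I+C\e^{9/2}\sqrt I$. Since $I(0)=0$ and $\mathsf t\le C\e^{-3}$, we
get $I\le C\e^3$. In the variables \eqref{trans} this gives
$\||\Psi_\e|^2-\varrho\|\le C\e^4$, and so $\|u_\e-u\|\le C\e^2$.

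In particular $\liminf_{\e\to0}\|u_\e(t)\|_{L^\infty}\ge\|u(t)\|_{L^\infty}$ for each
$t<T$. The last assertion now follows from Theorem \ref{main}. \carre

\begin{thebibliography}{99}\small
\bibitem{Be} R. Beals, {\it Characterization of pseudodifferential operators and
applications}, Duke Math. J. 44 (1977).
\bibitem{B} N. G. Berloff, {\it Evolution of rarefaction pulses into vortex rings},
Phys. Rev. B 65 (2002); arXiv:cond-mat/0107148.
\bibitem{BS} F. B\'ethuel, J.-C. Saut, {\it Travelling waves for the Gross-Pitaevskii
equation I}, Ann. Inst. H. Poincar\'e Phys. Th\'eor. 70 (1999).
\bibitem{C} D. Chiron, {\it Error bounds for the KdV/KP-I and gKdV/gKP-I asymptotic regime
for nonlinear Schr\"odinger type equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire
31 (2014).
\bibitem{CM} D. Chiron, M. Mari\c s, {\it Rarefaction pulses for the nonlinear
Schr\"odinger equation in the transonic limit}, Comm. Math. Phys. 326 (2014);
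arXiv:1210.1315.
\bibitem{CR} D. Chiron, F. Rousset, {\it The KdV/KP-I limit of the nonlinear Schr\"odinger
equation}, SIAM J. Math. Anal. 42 (2010).
\bibitem{PKW} M. del Pino, M. Kowalczyk, J. Wei, {\it Concentration on curves for nonlinear
Schr\"odinger equations}, Comm. Pure Appl. Math. 60 (2007).
\bibitem{FGW} G. Fibich, N. Gavish, X.-P. Wang, {\it Singular ring solutions of critical
and supercritical nonlinear Schr\"odinger equations}, Phys. D 231 (2007).
\bibitem{HPR} J. Holmer, G. Perelman, S. Roudenko, {\it A solution to the focusing 3d NLS
that blows up on a contracting sphere}, Trans. Amer. Math. Soc. 367 (2015).
\bibitem{IKT} A. D. Ionescu, C. E. Kenig, D. Tataru, {\it Global well-posedness of the KP-I
initial-value problem in the energy space}, Invent. Math. 173 (2008).
\bibitem{IN} R. J. I\'orio, W. V. L. Nunes, {\it On equations of KP-type}, Proc. Roy. Soc.
Edinburgh Sect. A 128 (1998).
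\bibitem{JR} C. A. Jones, P. H. Roberts, {\it Motions in a Bose condensate IV. Axisymmetric
solitary waves}, J. Phys. A 15 (1982).
\bibitem{KS} C. Klein, J.-C. Saut, {\it Numerical study of blow up and stability of
solutions of generalized Kadomtsev-Petviashvili equations}, J. Nonlinear Sci. 22 (2012);
arXiv:1010.5510.
\bibitem{K} E. A. Kuznetsov, {\it Instability of solitons and collapse of acoustic waves in
media with positive dispersion}, arXiv:2203.06737.
\bibitem{KMS} E. A. Kuznetsov, S. L. Musher, A. V. Shafarenko, {\it Collapse of acoustic
waves in media with positive dispersion}, JETP Lett. 37 (1983).
\bibitem{LZ} F. Lin, P. Zhang, {\it Semiclassical limit of the Gross-Pitaevskii equation in
an exterior domain}, Arch. Ration. Mech. Anal. 179 (2006).
\bibitem{LW} Yong Liu, J. Wei, {\it Nondegeneracy, Morse index and orbital stability of the
KP-I lump solution}, Arch. Ration. Mech. Anal. 234 (2019); arXiv:1703.09879.
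\bibitem{L} Yue Liu, {\it Strong instability of solitary-wave solutions to a
Kadomtsev-Petviashvili equation in three dimensions}, J. Differential Equations 180 (2002).
\bibitem{Ma} Y. Martel, {\it Asymptotic $N$-soliton-like solutions of the subcritical and
critical generalized Korteweg-de Vries equations}, Amer. J. Math. 127 (2005).
\bibitem{Me} F. Merle, {\it Construction of solutions with exactly $k$ blow-up points for
the Schr\"odinger equation with critical nonlinearity}, Comm. Math. Phys. 129 (1990).
\bibitem{MRS} F. Merle, P. Rapha\"el, J. Szeftel, {\it On collapsing ring blow up solutions
to the mass supercritical NLS}, Duke Math. J. 163 (2014); arXiv:1202.5218.
\bibitem{S} J.-C. Saut, {\it Remarks on the generalized Kadomtsev-Petviashvili equations},
Indiana Univ. Math. J. 42 (1993).
\bibitem{TF} S. K. Turitsyn, G. E. Falkovich, {\it Stability of magnetoelastic solitons and
self-focusing of sound in antiferromagnets}, Sov. Phys. JETP 62 (1985).
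\end{thebibliography}

\end{document}
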